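# Near-optimal spectral gaps for covers of closed hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed hyperbolic 3-manifold has finite covers of arbitrarily large injectivity radius with no new Laplace eigenvalue below $1-\varepsilon$, as conjectured by Magee and Thomas. We also prove that every number in $[0,1]$ is a limit of first eigenvalues of closed arithmetic hyperbolic 3-manifolds with volumes tending to infinity.

## 1. Introduction

The spectrum of the Laplacian on $\mathbb H^3$ is $[1,\infty)$. By Cheng's inequality, $\limsup\lambda_1\le 1$ along any sequence of closed hyperbolic 3-manifolds with volumes tending to infinity.

For a finite cover $M'\to M$, let $\lambda^{\rm new}(M')$ be the least eigenvalue on functions that sum to zero on each fibre. Magee and Thomas [MT, Conjecture 1.5] conjectured that every closed hyperbolic 3-manifold has covers $M_i$ of growing degree with $\lambda^{\rm new}(M_i)\ge1-o(1)$.

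**Previous results.** For surfaces, Hide and Magee [HM] proved Buser's conjecture that the optimal value $1/4$ can be approached. Louder and Magee, with Hide [LM], did this with covers of any closed surface. To our knowledge, the best results in dimension three were the following.

- Congruence manifolds give sequences with $\lambda_1\ge 975/1024$. This follows from the Jacquet–Langlands correspondence and the bound of Blomer and Brumley [BB], which improves Kim's $77/81$. No sequence with growing volume was known to have $\lambda_1\to1$.
- Magee and Thomas [MT] obtained the gap $1-o(1)$ for flat unitary bundles. By Gao, Kunnawalkam Elayavalli, Manzoor and Patchell [GKMP], the holonomy can be finite. Neither result controls the whole new spectrum of a cover.
- Sarnak conjectured that the first eigenvalues of finite-volume hyperbolic 3-orbifolds are dense in $[0,1]$ and discrete above $1$. Hide, Petri, Roig-Sanchis and Thomas [HPRT] proved density in $[0,\lambda_*]$ for a constant $0.0014<\lambda_*<0.88$.

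**New results.**

**Theorem 1.** *Let $M$ be a closed hyperbolic 3-manifold or 3-orbifold, and let $\lambda\in[0,1]$. There are connected finite manifold covers $M_i\to M$, with injectivity radii tending to infinity, such that $\lambda^{\rm new}(M_i)\to\lambda$.*

The case $\lambda=1$ proves the Magee–Thomas conjecture.

**Corollary 2.** *For every $\lambda\in[0,1]$ there are closed orientable arithmetic hyperbolic 3-manifolds $M_i$, with injectivity radii tending to infinity, such that $\lambda_1(M_i)\to\lambda$.*

This proves the three-dimensional analogue of Buser's conjecture and the density part of Sarnak's conjecture. Both results follow from a theorem valid in every dimension.

**Theorem 3.** *Let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be a cocompact lattice, let $h=n-1$, and let $\delta\in[h/2,h)$. Suppose $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex $X$, and every hyperplane stabilizer has critical exponent at most $\delta$ on $\mathbb H^n$. Then the conclusion of Theorem 1 holds for $M=\Gamma\backslash\mathbb H^n$ and every $\lambda\in[0,\delta(h-\delta)]$.*

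We do not prove that $\Gamma$ has strongly convergent permutation representations, and we obtain no rate of convergence.

**Method.** The key idea of [LM] is to map the group, injectively on a large ball, to a target that satisfies a Haagerup inequality. A subexponential loss in that inequality disappears on taking roots. We prove a counting form of Haagerup's inequality relative to hyperplanes (Section 3) and apply this idea to two targets.

The first target is a right-angled Coxeter group. It yields a finite cover whose hyperplanes are small compared with the cover (Section 4).

The second is the permutation group of the set $\mathrm{GL}_N(\mathbb F_p)$. We bend a linear representation along the hyperplanes, with random bending parameters that depend on the point being moved (Section 7). The relations of $\Gamma$ hold for every choice of parameters.

The bending resembles that of Johnson and Millson. Our trace estimate is modelled on those of Bordenave and of Mohanty–O'Donnell–Paredes [MOP] for graphs. Lemma 8 uses the Sarnak–Xue multiplicity argument, and Lemma 9 follows the girth argument of [GHSSV]. The idea of moving between covers one switch at a time comes from [Ma].

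## 2. Preliminaries

### Quoted results

**(Q1)** (Kahn–Marković [KM]; see [KW, §1] for this formulation.) Let $K>1$. In a closed orientable hyperbolic 3-manifold group, the $K$-quasi-Fuchsian closed surface subgroups are ubiquitous. In particular, any two points of $\partial\mathbb H^3$ are separated by the limit set of one of them.

**(Q2)** (Bergeron–Wise [BW, Theorem 1.4 and its proof].) Suppose a family of quasiconvex codimension-one subgroups of a hyperbolic group has limit sets separating every pair of boundary points. Then the group acts properly and cocompactly on a CAT(0) cube complex whose hyperplane stabilizers are commensurable with conjugates of members of the family.

**(Q3)** (Agol [A], Minasyan [Mi].) In a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex, every product of finitely many quasiconvex subgroups is closed in the profinite topology.

**(Q4)** (Tits, Vinberg; see [BjB, Proposition 4.2.5].) Consider a right-angled Coxeter group with finite generating set $A$. Suppose real linear maps $s_a$ and vectors $u_a$ satisfy $s_au_b=u_b+k_{ab}u_a$. Assume $k_{aa}=-2$, that $k_{ab}=0$ for distinct commuting generators, and that $k_{ab}\ge2$ otherwise. If $a_1\cdots a_lb$ is reduced, then $s_{a_1}\cdots s_{a_l}u_b$ is a combination of the $u_a$ with nonnegative coefficients, not all zero. A word is reduced unless two equal letters are separated only by letters commuting with them.

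**(Q5)** ([Bo, Proposition 2.2].) The subgroup of $\mathrm{GL}_N(\mathbb C)$ generated by a family of connected algebraic subgroups is algebraic, and is a finite product of members of the family.

### The cube complex

Until Section 10 we assume the hypotheses of Theorem 3. After subdividing $X$, no element of $\Gamma$ exchanges the sides of a hyperplane. Fix an invariant co-orientation of the hyperplanes.

Paths are edge paths, and $d$ is the path metric on vertices. A path is geodesic exactly when it crosses no hyperplane twice. A sequence of vertices is *aligned* if it lies in that order on a geodesic. Let $I(y,z)$ be the set of vertices on geodesics from $y$ to $z$.

The *carrier* $\mathcal N_H$ of a hyperplane $H$ is the set of endpoints of edges dual to $H$. It is convex, and the stabilizer $\Gamma_H$ acts on it with finitely many orbits. An edge starting in $\mathcal N_H$ ends in $\mathcal N_H$ exactly when its hyperplane equals or crosses $H$. Let $\mathcal C$ be the graph whose vertices are hyperplanes and whose edges are crossing pairs, with metric $d_{\mathcal C}$.

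Fix a vertex $o$ and an equivariant map $\iota$ from the vertices of $X$ to $\mathbb H^n$. Put
$$\|y,z\|=d_{\mathbb H^n}(\iota y,\iota z),\qquad B(R)=\{g\in\Gamma:\|o,go\|\le R\}.$$
The letter $C$ denotes constants that may change from line to line. Since $\iota$ is a quasi-isometry, volume growth and the Morse lemma give
$$\#\{z:\|y,z\|\le t\}\le Ce^{ht},\qquad |I(y,z)|\le C(1+d(y,z)),\tag{2.1}$$
$$\sum_{i=1}^k\|z_{i-1},z_i\|\le\|z_0,z_k\|+Ck\quad\text{for aligned }z_0,\dots,z_k.\tag{2.2}$$
Fix $C_0$ with $d(o,go)\le C_0R$ for all $R\ge1$ and $g\in B(R)$. **Throughout, $r=\lceil C_0R\rceil$.** Fix $c_0$ such that each side of a geodesic quadrilateral lies within $c_0$ of the other three.

### Thin relations

A symmetric $\Gamma$-invariant set $\mathcal E$ of pairs of vertices is *$(s,K)$-thin* if
$$\#\{z:(y,z)\in\mathcal E,\ \|y,z\|\le t\}\le Ke^{st}\quad\text{for all }y\text{ and all }t\ge0.$$
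It is *$s$-thin* if this holds for some $K$.

Suppose $\mathcal E_i$ is $(s,K_i)$-thin for $i\le k$. Given $z_0$, the number of aligned sequences with $(z_{i-1},z_i)\in\mathcal E_i$ and $\|z_0,z_k\|\le t$ is at most
$$(C(t+k))^kK_1\cdots K_k\,e^{st}.\tag{2.3}$$
To see this, round the $k$ lengths up to integers and use (2.2).

Call a pair of vertices *mural* if some geodesic joining them lies within $c_0$ of a union of three carriers. **Mural pairs are $s$-thin for every $s>\delta$.**

Indeed, take $s'\in(\delta,s)$. Boundedly many carriers come within $c_0+1$ of a given vertex. The $(c_0+1)$-neighbourhood of $\mathcal N_H$ is a finite union of $\Gamma_H$-orbits. By cocompactness, the pairs lying in a common such neighbourhood are therefore $s'$-thin. The geodesic joining a mural pair can be cut greedily into three such pairs, and (2.3) applies.

## 3. A counting form of Haagerup's inequality

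Fix $s>\delta$ and $R\ge2$. A *list* is a set of hyperplanes whose carriers are within distance $r$ of $o$. A vertex $y$ is *attached* to a list $\mathcal L$ if $y=o$, or if $y\in\mathcal N_{H'}$ for some $H'$ with $d_{\mathcal C}(H',\mathcal L)\le2$.

**Lemma 4.** *Let $\mathcal E$ be $(s,K)$-thin, let $k\ge1$, and let $\mathcal S\subset B(R)^m$. Suppose that for each $(g_1,\dots,g_m)\in\mathcal S$ and each $j$ we are given lists $\mathcal L_j,\mathcal L'_j$ of size at most $k$ such that:*

1. *$\mathcal L_j$ depends only on $g_1,\dots,g_{j-1}$, and $\mathcal L'_j$ depends only on $g_{j+1},\dots,g_m$;*
2. *there is an aligned sequence $o,y,y',g_jo$ with $y$ attached to $\mathcal L_j$, with $g_j^{-1}y'$ attached to $\mathcal L'_j$, and with $(y,y')\in\mathcal E$.*

*Then $|\mathcal S|\le(CkKR^6e^{sR})^m$, where $C$ depends only on $s$ and the data fixed in Section 2.*

*Proof.* For each hyperplane $H$ fix a vertex $p_H\in\mathcal N_H$ nearest to $o$. Put
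$$U(\mathcal L)=\{o\}\cup\bigcup_{H\in\mathcal L}I(o,p_H).$$
For our lists, $|U(\mathcal L)|\le CkR$ by (2.1).

If $y$ is attached to $\mathcal L$, there is $\tilde y\in U(\mathcal L)\cap I(o,y)$ with $(\tilde y,y)$ mural. This is clear if $y=o$. Otherwise, for some $H\in\mathcal L$, the vertices $p_H$ and $y$ are joined by three consecutive geodesics, each lying in a carrier. Every geodesic from $p_H$ to $y$ lies within $c_0$ of these carriers. So we can take $\tilde y$ to be the median of $o,p_H,y$.

Doing this at both ends gives, for each tuple and each $j$, an aligned sequence
$$o,\ \tilde y,\ y,\ y',\ \tilde y',\ g_jo$$
with $\tilde y\in U(\mathcal L_j)$ and $g_j^{-1}\tilde y'\in U(\mathcal L'_j)$. Its second and fourth steps are mural.

Record the five lengths $\|\cdot,\cdot\|$, rounded up. Let $a_j$ be the first, $b_j$ the sum of the middle three, and $c_j$ the last. By (2.2), $a_j+b_j+c_j\le R+C$. There are at most $(CR^5)^m$ records.

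Fix a record. Given $g_1,\dots,g_{j-1}$, there are at most $CkR$ choices of $\tilde y$. There are then at most $CKe^{sb_j}$ choices of $\tilde y'$, and at most $Ce^{hc_j}\le Ce^{2sc_j}$ choices of $g_j$. So the number of tuples with this record is at most
$$(CkKR)^m\exp\Big(s\sum_j(b_j+2c_j)\Big).$$
Choosing $g_m^{-1},\dots,g_1^{-1}$ in that order gives the same bound with $a_j$ in place of $c_j$. The geometric mean of the two bounds is at most $(CkKRe^{sR})^m$. Now sum over records. ∎

## 4. A finite cover with small hyperplanes

For a finite-index normal subgroup $\Gamma_1$, put $Q=\Gamma/\Gamma_1$. Let $V$ be the quotient graph $\Gamma_1\backslash\mathcal C$, with multiple edges merged. The *type* of a hyperplane is its image in $V$.

**Proposition 5.** *Let $s>\delta$. There is an integer $\nu$ such that, for every integer $\kappa\ge1$, some torsion-free finite-index normal subgroup $\Gamma_1$ has the following properties.*

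*(a) If the carriers of two hyperplanes meet, their types are equal only if the hyperplanes are equal, and adjacent only if the hyperplanes cross.*

*(b) Every vertex of $V$ has degree at most $\nu$, and its stabilizer in $Q$ has order at most $\nu$.*

*(c) Call a pair of vertices of $X$* poor *if the hyperplanes separating them have fewer than $\kappa$ types. Then poor pairs are $s$-thin.*

*Proof.* **Step 1: a Coxeter target.** Fix $s'\in(\delta,s)$ and a large $R$, to be chosen in Step 3. There is a torsion-free finite-index normal subgroup $\Lambda$ such that, whenever $d(\mathcal N_H,\mathcal N_{H'})\le2r$ and $j\in\{0,1,2\}$,
$$d_{\mathcal C}(H,\Lambda H')\le j\ \Longrightarrow\ d_{\mathcal C}(H,H')\le j.\tag{4.1}$$

Indeed, each $\Gamma_H$ has finitely many orbits on the hyperplanes crossing $H$. Hence $\{\gamma:d_{\mathcal C}(H,\gamma H')\le j\}$ is a finite union of translates of products of at most three hyperplane stabilizers. By (Q3) it is profinitely closed. If it omits $1$, it misses some finite-index normal subgroup. There are finitely many orbits of pairs $H,H'$ to consider, and Selberg's lemma removes torsion.

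Let $W$ be the right-angled Coxeter group generated by the vertices of $\Lambda\backslash\mathcal C$, with two generators commuting when their distance is **at most two**. Its Cayley graph is the 1-skeleton of a CAT(0) cube complex $\Sigma$. Each hyperplane of $\Sigma$ is labelled by a generator, and crossing hyperplanes have commuting labels.

Label each edge of $X$ by the $\Lambda$-orbit of its hyperplane. Multiplying labels along paths from $o$ defines a map $\Psi:X\to\Sigma$. It sends each hyperplane $H$ into a hyperplane $\widehat H$. It is equivariant for the homomorphism
$$\Gamma\to W\rtimes(\Gamma/\Lambda),\qquad\gamma\mapsto(\Psi(\gamma o),\gamma\Lambda).$$
Let $\Pi\le\Lambda$ be the kernel. The group $\Gamma/\Pi$ is residually finite because $W$ is.

The labels of the edges in a carrier commute pairwise, so they generate a finite group. The image of $\Gamma_H\cap\Lambda$ is conjugate into this group. Thus every $\Gamma_H$ has finite image in $\Gamma/\Pi$.

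**Step 2: short lists.** For a vertex $x$, let $\mathcal D(x)$ be the set of $H$ with $d(o,\mathcal N_H)\le r$ such that $\widehat H$ separates $\Psi(o)$ from $\Psi(x)$. We claim that $\mathcal D(x)$ lies within $d_{\mathcal C}$-distance two of a list $\mathcal L(x)$ of size at most $r+1$.

We may assume $\mathcal D(x)$ is nonempty. Choose $H_*\in\mathcal D(x)$ with carrier farthest from $o$. Let $\mathcal L(x)$ consist of $H_*$ and the hyperplanes crossed by a shortest path from $o$ to $\mathcal N_{H_*}$.

Suppose $H\in\mathcal D(x)$ and $d_{\mathcal C}(H,H_*)>2$. By (4.1), the labels of $H$ and $H_*$ do not commute. So $\widehat H$ and $\widehat H_*$ are disjoint. Both separate $\Psi(o)$ from $\Psi(x)$, so one of them separates $\Psi(o)$ from the carrier of the other.

If $\widehat H$ does, our shortest path contains an edge with the label of $H$. By (4.1) this edge is dual to $H$, so $H\in\mathcal L(x)$. If $\widehat H_*$ does, the same argument shows that a shortest path from $o$ to $\mathcal N_H$ crosses $H_*$. This contradicts the choice of $H_*$, and the claim follows.

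**Step 3: growth of $\Pi$.** Let $\mathcal S$ be the set of tuples in $B(R)^m$ with product in $\Pi$. For such a tuple and an index $j$, put
$$x=(g_1\cdots g_{j-1})^{-1}o,\qquad x'=g_{j+1}\cdots g_mo.$$
Then $\Psi(x)=\Psi(g_jx')$.

By (4.1), the labels on a geodesic from $o$ to $g_jo$ are distinct. So for each $H$ that it crosses, $\widehat H$ separates $\Psi(o)$ from $\Psi(g_jo)$. Consequently $H\in\mathcal D(x)$ or $g_j^{-1}H\in\mathcal D(x')$.

Let $y=y'$ be the end of the last edge of the first kind, or $o$ if there is none. The next edge, if any, is of the second kind. Lemma 4 applies with lists $\mathcal L(x),\mathcal L(x')$ and with $\mathcal E$ the diagonal. It gives
$$|\mathcal S|\le(CR^7e^{s'R})^m,$$
with $C$ independent of $R$ and $\Lambda$.

By cocompactness, there is $C_1$ with $B(m(R-C_1))\subset B(R)\cdots B(R)$, where there are $m$ factors. Choose $R$ so that $CR^7e^{s'R}\le e^{s(R-C_1)}$. Then for some $C'$,
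$$|\Pi\cap B(t)|\le C'e^{st}\quad\text{for all }t\ge0.\tag{4.2}$$

**Step 4: choice of $\Gamma_1$.** By Step 1 we can choose $\nu$ bounding, for all $H$, the index $[\Gamma_H:\Gamma_H\cap\Pi]$, the number of $\Pi$-orbits meeting $\mathcal N_H$, and the number of $\Pi$-orbits of hyperplanes crossing $H$.

Given $\kappa$, only finitely many conjugacy classes in $\Gamma$ move some vertex by at most $2\kappa\nu$. By residual finiteness, choose a finite-index normal subgroup $\Gamma_1$, with $\Pi\le\Gamma_1\le\Lambda$, in which every such element belongs to $\Pi$. Then (a) follows from (4.1), and (b) from the choice of $\nu$.

A geodesic joining a poor pair $(y,z)$ meets at most $\kappa\nu$ orbits of $\Gamma_1$. If $d(z,\Pi y)\ge\kappa\nu$, it contains vertices at distances $0,1,\dots,\kappa\nu$ from $\Pi y$. These lie in distinct $\Pi$-orbits, each meeting the ball of radius $\kappa\nu$ about $y$. They therefore lie in distinct $\Gamma_1$-orbits, a contradiction.

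So $d(z,\Pi y)<\kappa\nu$. Now (c) follows from (4.2), normality of $\Pi$, and cocompactness. ∎

## 5. A configuration of vectors

Let a finite group $Q$ act on a finite simple graph $V$. Put $A=V\times Q$, with the diagonal action, which is free. Call $(v,q),(w,q')\in A$ *close* if $v$ and $w$ are equal or adjacent. Let $\operatorname{st}(v)$ consist of $v$ and its neighbours.

**Proposition 6.** *For every $\nu$ there is $\kappa>2\nu+2$ with the following property. Suppose all degrees and stabilizer orders in $V$ are at most $\nu$. Then there are a faithful permutation representation $\rho$ of $Q$ on $E=\mathbb Q^N$, equivariant families $u_a\in E$ and $\alpha_a\in E^*$ indexed by $A$, and $\phi\in E^*$, such that:*

1. *$\alpha_a(u_b)=\delta_{ab}$ if $a,b$ are close;*
2. *$\alpha_a(u_b)<-1$ if $a,b$ are not close, and $\phi(u_a)>0$ for all $a$;*
3. *if $S\subset V$ and $|S|\ge\kappa$, the $u_a$ with $a\in S\times Q$ span $E$, and the corresponding $\alpha_a$ span $E^*$.*

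*Proof.* Put $k=\nu^2+2\nu+3$ and $E=\mathbb Q^k\otimes\mathbb Q[Q]$, with $Q$ acting on the second factor. Let $\phi$ be the sum of the first coordinates of the $|Q|$ summands.

Call a real equivariant configuration *admissible* if it satisfies (1) and, for each $v$, the vectors indexed by $\operatorname{st}(v)\times Q$ are linearly independent.

Admissible configurations have a rational parametrization. Choose vectors $u_{(v,1)}$ and covectors $\beta_v$ freely, subject to the Zariski-open independence condition. Let $\alpha_{(v,1)}$ be the orthogonal projection of $\beta_v$ onto the affine space prescribed by (1), and extend equivariantly. This map is defined over $\mathbb Q$ and produces every admissible configuration.

Condition (2) is open in the real topology. For each $S$, condition (3) is Zariski open. It therefore suffices to satisfy each of these conditions separately by an admissible configuration. A rational parameter will then satisfy them all.

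We use vectors $u_{(v,q)}=\xi(q^{-1}v)\otimes q$, where $\xi:V\to\mathbb Q^k$ takes linearly independent values on each star.

**Condition (2).** Take $\xi(v)=(1,t_v,\dots,t_v^{k-1})$ with distinct integers $t_v$. Let $\beta_v$ be the covector whose component on the summand $q$ is the coefficient vector of
$$\prod_{w\in\operatorname{st}(v)}(t-t_{q^{-1}w})^2.$$
It vanishes on $u_b$ for $b$ close to $(v,1)$ and is positive on every other $u_b$. Choose any $\alpha_{(v,1)}$ satisfying (1), and subtract a large multiple of $\beta_v$.

**Condition (3) for a given $S$.** It suffices to find a colouring $c:V\to\{1,\dots,k\}$ that is injective on every star and surjective on every translate $qS$. We can then let $\xi(v)$ be the $c(v)$-th basis vector, and let $\alpha_a$ be the coordinate functional of $u_a$.

Put $\kappa=l(\nu+1)^4$, with $l$ large. Replace $S$ by a subset of $l$ vertices at pairwise distances at least five. Give each vertex of $V$ an independent uniform colour. Keep that colour if no other vertex within distance two received it.

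A given vertex receives and keeps a given colour with probability at least $k^{-1}(1-\nu^2/k)\ge k^{-2}$. So the event that some colour is kept nowhere on $qS$ has probability at most $k(1-k^{-2})^l$. Each such event is mutually independent of all but at most $l^2\nu(\nu+1)^4$ of the others.

For $l$ large in terms of $\nu$, the Lovász local lemma gives an outcome avoiding all these events. Since $k>\nu^2$, the kept colours extend greedily to a colouring in which distinct vertices within distance two differ. ∎

**Fixed data.** Fix $s>\delta$. Take $\nu$ from Proposition 5, then $\kappa$ from Proposition 6, then $\Gamma_1$ and the configuration. Regard $\rho$ as a representation of $\Gamma$. From now on constants may depend on these choices.

For $t\ne0$ put
$$Y_a(t)=1+(t-1)u_a\alpha_a .$$
This is multiplicative in $t$, has determinant $t$, and satisfies $\rho(g)Y_a(t)\rho(g)^{-1}=Y_{ga}(t)$. If $a,b$ are close, then $Y_a(t)$ commutes with $Y_b(t')$ and preserves the line $[u_b]$.

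For a hyperplane $H$ of type $v$, put $A_H=\{v\}\times Q$. Assign the involution $\prod_{a\in A_H}Y_a(-1)$ to each edge dual to $H$. Let $Z(y,z)$ be the product of these matrices along a path from $y$ to $z$. It is independent of the path, because the product around each square is trivial.

**Lemma 7.**

*(a) Let $z\in\mathcal N_H$, $a\in A_H$, $z'\in\mathcal N_{H'}$ and $a'\in A_{H'}$. If $Z(o,z)u_a$ and $Z(o,z')u_{a'}$ are proportional, then $(H,a)=(H',a')$.*

*(b) If $g\ne1$, then $Z(o,go)\rho(g)\ne1$.*

*Proof.* The sequence of types along a geodesic is reduced in the right-angled Coxeter group of $V$. To see this, suppose an edge dual to $H$, of type $v$, is followed by edges of types adjacent to $v$ and then by an edge of type $v$. By Proposition 5(a), the intermediate edges stay in $\mathcal N_H$, and the last edge is dual to $H$. This is impossible on a geodesic.

Replacing each type $v$ by all the letters of $\{v\}\times Q$ gives a reduced word in the right-angled Coxeter group on $A$ in which close letters commute. Apply (Q4) with $s_a=Y_a(-1)$. For $z\in\mathcal N_H$ and $a\in A_H$, it gives the first case of
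$$\phi(Z(y,z)u_a)\ \begin{cases}>0&\text{if }H\text{ does not separate }y\text{ from }z,\\<0&\text{otherwise.}\end{cases}\tag{5.1}$$
The second case follows by moving $z$ across $H$, which negates $u_a$.

For (a), multiply the proportionality by $Z(y,o)$ and let $y$ vary. By (5.1), $H$ and $H'$ induce the same partition of the vertices, so $H=H'$. Then $Z(z,z')u_{a'}=\pm u_{a'}$, and Proposition 6(1) gives $a=a'$.

For (b), suppose first that $go\ne o$. Let $H$ be the last hyperplane crossed by a geodesic from $o$ to $go$, and let $a\in A_H$. By (5.1), $Z(o,go)\rho(g)$ sends $u_{g^{-1}a}$ to a vector on which $\phi$ is negative. So it is not the identity.

If $go=o$, then $g$ has finite order. Hence $g\notin\Gamma_1$ and $\rho(g)\ne1$. ∎

## 6. Reduction modulo $p$

Let $p$ be a large prime, and reduce the configuration modulo $p$. Put
$$G=\mathrm{GL}_N(\mathbb F_p),\qquad R=(\log p)^{1/4},\qquad D=\lceil e^{R^2}\rceil .$$
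Asymptotic notation refers to $p\to\infty$. Let $\ell^2_0(G)$ be the space of functions with zero sum, and let $\|\cdot\|_0$ be the operator norm on it. Define orthogonal projections
$$P_a\psi(x)=\frac1{p-1}\sum_{t\in\mathbb F_p^\times}\psi(xY_a(t)).$$

**Lemma 8.** *There is $c>0$ with the following property for large $p$. If $l\le|Q|r$ and $a_1,\dots,a_l$ include all of $S\times Q$ for some $S$ with $|S|\ge\kappa$, then $\|P_{a_1}\cdots P_{a_l}\|_0\le p^{-c}$.*

*Proof.* We first work in characteristic zero. Let $\mathfrak g$ be the Lie algebra generated by the rank-one idempotents $e_a=u_a\alpha_a$, for $a\in S\times Q$. For such an idempotent $e$ and any $B\in\mathfrak g$,
$$[e,[e,B]]-[e,B]=2Be-2eBe,$$
and $eBe$ is a multiple of $e$. So $Be\in\mathfrak g$, and $\mathfrak g$ contains all products of the $e_a$.

Given $a,b\in S\times Q$, choose $a'\in S\times Q$ close to neither. Then $e_ae_{a'}e_b$ is a nonzero multiple of $u_a\alpha_b$. By Proposition 6(3), $\mathfrak g=\operatorname{End}(E)$.

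By (Q5), some product map $(t_1,\dots,t_j)\mapsto Y_{b_1}(t_1)\cdots Y_{b_j}(t_j)$, with $b_i\in S\times Q$, is onto $\mathrm{GL}_N(\mathbb C)$. Hence its Jacobian determinant in some $N^2$ of the variables is a nonzero polynomial. There are finitely many $S$. So $j$ is bounded, and these polynomials remain nonzero modulo large $p$.

Put $T=P_{a_1}\cdots P_{a_l}$. Then $(T^*T)^j$ averages right translations over the law $\mu$ of a product of $2jl$ independent factors $Y_a(t)$. The sequence of indices contains $b_1,\dots,b_j$ as a subsequence.

Consider the Jacobian determinant of this long product in the corresponding $N^2$ variables. It is nonzero, as we see by setting the variables outside the subsequence equal to $1$. Its degree is $O(r)$. By the Schwartz–Zippel lemma it vanishes with probability $O(r/p)$.

Let $\mu'$ be the part of $\mu$ coming from parameters where it does not vanish. Fix all but the chosen $N^2$ variables. By Bézout's inequality, each matrix has at most $(N^2)^{N^2}$ preimages with nonzero Jacobian. Therefore $\mu'(x)\le C/|G|$ for all $x$. By Plancherel's formula, every irreducible unitary representation $\tau$ of $G$ satisfies
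$$\dim\tau\cdot\|\tau(\mu')\|^2\le|G|\sum_x\mu'(x)^2\le C.$$

If $\tau$ is nontrivial on $\mathrm{SL}_N(\mathbb F_p)$, it is nontrivial on $\mathrm{SL}_2(\mathbb F_p)$. Frobenius's bound gives $\dim\tau\ge(p-1)/2$, so $\|\tau(\mu)\|\le Cp^{-1/2}$. Every other nontrivial $\tau$ is a character of the determinant, and is killed by each $P_a$. Thus $\|T\|_0^{2j}\le Cp^{-1/2}$. ∎

Put $\theta_0=-1$, and let $\theta_1,\dots,\theta_D\in\mathbb F_p^\times$. A *product along* a path crossing $H_1,\dots,H_l$, in that order, is a matrix
$$Y=\prod_{i=1}^l\prod_{a\in A_{H_i}}Y_a(t_{i,a}),\qquad t_{i,a}\in\{\theta_0^{\pm1},\dots,\theta_D^{\pm1}\}.$$
For $a\in A_H$, a line in $\mathbb F_p^N$ is *seen at $(H,a)$* if it equals $[Yu_a]$ for some product $Y$ along a path of length at most $r$ from $o$ to $\mathcal N_H$. We then also say it is seen at $H$.

**Lemma 9.** *For large $p$, one can choose $\theta_1,\dots,\theta_D$ such that:*

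*(a) each line is seen at no more than one pair $(H,a)$;*

*(b) $Y\rho(g)\ne1$ whenever $1\ne g\in B(R)$ and $Y$ is a product along a geodesic from $o$ to $go$;*

*(c) $\big|D^{-1}\sum_{i=1}^D\chi(\theta_i)\big|\le D^{-1/3}$ for every nontrivial character $\chi$ of $\mathbb F_p^\times$.*

*Proof.* Choose the $\theta_i$ independently and uniformly. There are at most $D^{Cr}$ choices of paths, indices and signs to consider in (a) and (b).

For each choice, failure forces certain Laurent polynomials in $\theta_1,\dots,\theta_D$ to vanish. These are the $2\times2$ minors of a pair of vectors, or the entries of $Y\rho(g)-1$. After multiplication by monomials they have degree $O(r)$.

By Lemma 7, one of them has a nonzero rational value at $(-1,\dots,-1)$. The numerator and denominator of that value are at most $C^r<p$ in absolute value. So this polynomial is nonzero modulo $p$. By Schwartz–Zippel, (a) or (b) fails with probability at most $CrD^{Cr}/p=e^{O(R^3)-R^4}=o(1)$.

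By Hoeffding's inequality, (c) fails with probability at most $4p\exp(-D^{1/3}/4)=o(1)$. ∎

Fix such a choice.

## 7. The covers

Let $f$ be any function from the lines in $\mathbb F_p^N$ to $\{0,\dots,D\}$. For an oriented edge $e$ dual to $H$, let $\epsilon(e)=\pm1$ record its co-orientation. Define the *transport* of $x\in G$ along $e$ by
$$x\cdot e=x\prod_{a\in A_H}Y_a\big(\theta_{f([xu_a])}\big)^{\epsilon(e)}.\tag{7.1}$$
We say that this step *queries* the lines $[xu_a]$ at $H$. The values of $f$ on them are the *answers*.

The step preserves $[xu_b]$ whenever $b$ is close to the elements of $A_H$. It follows that reversing an edge inverts its transport, and that transport around a square is trivial. Since $X$ is simply connected, transport along a path depends only on its endpoints. Write it as $x\cdot(y,z)$. The lines queried at $H$ are constant along $\mathcal N_H$, so all geodesics with the same endpoints query the same lines.

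Equivariance of the configuration gives
$$(x\rho(g)^{-1})\cdot ge=(x\cdot e)\rho(g)^{-1},\tag{7.2}$$
with the same queries on both sides. Hence
$$x*g=(x\cdot(o,go))\,\rho(g)$$
is a right action of $\Gamma$ on the set $G$. Let $M_f\to M$ be the associated cover, which may be disconnected. Put $\pi_f(g)\psi(x)=\psi(x*g)$.

By Lemma 9(b), no nontrivial element of $B(R)$ fixes a point of $G$. So **for every $f$, the cover $M_f$ is a manifold of injectivity radius at least $R/2-C$.**

A *stage* consists of transport along a geodesic from $o$ to $go$, where $g\in B(R)$, followed by multiplication by $\rho(g)$. Suppose a stage takes $x$ to $x'$. The following hold whatever answers are given.

**(S1)** No line is queried twice in the stage.

**(S2)** If $\ell$ is queried at $H$, then $x^{-1}\ell$ is seen at $H$, and $x'^{-1}\ell$ is seen at $g^{-1}H$.

The first assertion of (S2) is immediate from the definitions. The second follows by reversing the path and translating it by $g^{-1}$. Lemma 9(a) gives (S1), because a geodesic crosses each hyperplane at most once.

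## 8. Two norm estimates

Fix coefficients $c_g\in[0,1]$ and put $F_f=\sum_{g\in B(R)}c_g\pi_f(g)$. Both estimates below are uniform in the coefficients.

**Proposition 10.** *If the values of $f$ are independent and uniform in $\{1,\dots,D\}$, then $\mathbb E\|F_f\|_0^2\le e^{2sR+o(R)}$.*

*Proof.* **Step 1: centring.** Put $L=\lceil\sqrt r\,\rceil$. For each $g\in B(R)$, choose a geodesic from $o$ to $go$. Cut it into at most $L$ *blocks* $\beta_1,\beta_2,\dots$, each of length at most $L$. A block is *poor* if its endpoints form a poor pair, and *rich* otherwise.

Put $T_\beta\psi(x)=\psi(x\cdot\beta)$ and $\mathsf R_g\psi(x)=\psi(x\rho(g))$. Then $\pi_f(g)=T_{\beta_1}T_{\beta_2}\cdots\mathsf R_g$.

By (S1), the answers within a block are independent and uniform. So $\mathbb ET_\beta$ is the ordered product of the operators that average right translation by $Y_a(\theta_i)^{\pm1}$ over $1\le i\le D$. By Lemma 9(c), each of these is within $D^{-1/3}$ of $P_a$ in norm. For a rich block, Lemma 8 gives
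$$\|\mathbb ET_\beta\|_0\le\eta:=p^{-c}+|Q|rD^{-1/3}.$$

Define $\tilde\pi(g)$ by replacing $T_\beta$ with $T_\beta-\mathbb ET_\beta$ for each rich block. Put $\tilde F=\sum c_g\tilde\pi(g)$. All these operators preserve $\ell^2_0(G)$, and
$$\|F_f-\tilde F\|_0\le|B(R)|\big((1+\eta)^L-1\big)=o(1).\tag{8.1}$$

**Step 2: cancellation.** Put $m=2\lceil\log|G|\rceil=O(R^4)$. Taking traces on all of $\ell^2(G)$, we have
$$\mathbb E\|\tilde F\|^m\le\sum_{\mathbf g\in B(R)^m}\Big|\mathbb E\operatorname{tr}\big[\tilde\pi(g_1)\tilde\pi(g_2^{-1})^*\cdots\tilde\pi(g_{m-1})\tilde\pi(g_m^{-1})^*\big]\Big|.\tag{8.2}$$
By (7.2), $\tilde\pi(g^{-1})^*$ has the same form as $\tilde\pi(g)$, for a possibly different subdivided geodesic from $o$ to $go$. So $\mathbf g$ specifies $m$ stages, whose blocks have positions in $\{1,\dots,m\}\times\{1,\dots,L\}$.

Take an independent copy of $f$ for each position. For a set $J$ of positions, the *$J$-process* runs the $m$ stages. It uses the private copy in each block with position in $J$, and $f$ in every other block. The expected trace in (8.2) equals
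$$\sum_{x\in G}\ \sum_{J\subset\{\text{rich positions}\}}(-1)^{|J|}\,\mathbb P(\text{the }J\text{-process takes }x\text{ to }x).$$

Expand each probability over *transcripts*, meaning complete sequences of answers. Given $x$ and $\mathbf g$, a transcript determines all states and all queried lines, independently of $J$. Call a block *isolated* in a transcript if none of its lines is queried in another block.

Adding the position of an isolated block to $J$, or removing it, does not change the probability of the transcript. So transcripts with an isolated rich block cancel in the signed sum. Therefore
$$\mathbb E\|\tilde F\|^m\le\sum_{x\in G}\sum_J\mathbb E|\mathcal S_{x,J}|.\tag{8.3}$$
Here $J$ ranges over all $2^{mL}$ sets of positions. The set $\mathcal S_{x,J}$ consists of the tuples for which the $J$-process takes $x$ to $x$ with no isolated rich block.

**Step 3: counting.** Fix $x$, $J$ and all the random functions. For $\mathbf g\in\mathcal S_{x,J}$, let $x_j$ be the state after stage $j$, so $x_0=x_m=x$. Define two lists:

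- $\mathcal L_j$ consists of the hyperplanes at which $x_{j-1}^{-1}\ell$ is seen, for lines $\ell$ queried before stage $j$.
- $\mathcal L'_j$ consists of the hyperplanes at which $x_j^{-1}\ell$ is seen, for lines $\ell$ queried after stage $j$.

By Lemma 9(a), both have size at most $m|Q|r=O(R^5)$. The first depends only on $g_1,\dots,g_{j-1}$. The second depends only on $g_{j+1},\dots,g_m$, because the process can be run backwards from $x_m=x$.

A rich block in stage $j$ shares a line with another block. By (S1), that block belongs to another stage. By (S2), the rich block therefore contains an edge dual to a member of $\mathcal L_j\cup g_j\mathcal L'_j$.

On the geodesic of stage $j$, let $y$ be the end of the last edge dual to a member of $\mathcal L_j$, or $o$ if there is none. Let $y'$ be the start of the first subsequent edge dual to a member of $g_j\mathcal L'_j$, or $g_jo$ if there is none. No complete rich block lies between $y$ and $y'$.

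Let $\mathcal E$ consist of the pairs at distance at most $r$ joined by an aligned sequence of $L+2$ steps, where the first and last steps have $d$-length at most $L$ and the others are poor. Trivial steps are allowed. Then $(y,y')\in\mathcal E$. By Proposition 5(c) and (2.3), $\mathcal E$ is $(s,K)$-thin with $K\le(CR)^{L+2}=e^{o(R)}$.

Lemma 4 now gives $|\mathcal S_{x,J}|\le e^{m(sR+o(R))}$. By (8.3),
$$\big(\mathbb E\|\tilde F\|^m\big)^{1/m}\le|G|^{1/m}\,2^L\,e^{sR+o(R)}=e^{sR+o(R)}.$$
Together with (8.1), this proves the proposition. ∎

**Proposition 11.** *If $f$ and $f'$ take values in $\{0,\dots,D\}$ and differ at only one line $\ell$, then $\|F_f-F_{f'}\|\le CR^6e^{sR}$.*

*Proof.* Let $U_f(x,x')$ be the number of $g\in B(R)$ whose stage, using $f$, takes $x$ to $x'$ and queries $\ell$. Reversing stages shows that the matrix $U_f$ is symmetric.

Its trace $\operatorname{tr}U_f^m$ counts closed sequences of $m$ stages, each of which queries $\ell$. Fix the initial state. Let $\mathcal L_j$ and $\mathcal L_j'$ consist of the unique hyperplanes at which $x_{j-1}^{-1}\ell$ and $x_j^{-1}\ell$ are seen. Let $y=y'$ be an endpoint of the edge that queries $\ell$.

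By (S2), Lemma 4 applies with $k=1$ and $\mathcal E$ the diagonal. It gives $\operatorname{tr}U_f^m\le|G|(CR^6e^{sR})^m$. Letting $m\to\infty$ through even integers, we get $\|U_f\|\le CR^6e^{sR}$. The same holds for $f'$.

A stage that does not query $\ell$ is identical for $f$ and $f'$. So $|F_f-F_{f'}|\le U_f+U_{f'}$ entrywise, and the result follows. ∎

## 9. Proof of Theorem 3

New functions on $M_f$ are maps $\Phi:\mathbb H^n\to\ell^2_0(G)$ with $\Phi(gz)=\pi_f(g)\Phi(z)$. Fix a bounded fundamental domain $\mathcal F$ for $\Gamma$. Put $R'=R-2\sup_{z\in\mathcal F}d_{\mathbb H^n}(z,\iota o)$.

Let $\mathcal K_f$ be the operator that integrates a new function over balls of radius $R'$. On $L^2(\mathcal F;\ell^2_0(G))$ it has kernel
$$F_f^{z,w}=\sum_{g\in\Gamma}\mathbf 1\big[d_{\mathbb H^n}(z,gw)\le R'\big]\,\pi_f(g).$$
This has the form considered in Section 8. By Cauchy–Schwarz,
$$\|\mathcal K_f\|^2\le\iint_{\mathcal F\times\mathcal F}\|F_f^{z,w}\|_0^2\,dz\,dw,$$
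and likewise for differences. Proposition 10 therefore gives a function $f_0$ with
$$\|\mathcal K_{f_0}\|\le e^{sR+o(R)}.\tag{9.1}$$
Proposition 11 gives, whenever $f$ and $f'$ differ at one line,
$$\|\mathcal K_f-\mathcal K_{f'}\|\le CR^6e^{sR}.\tag{9.2}$$

By Selberg's mean value principle, $\mathcal K_f$ acts on Laplace eigenfunctions of eigenvalue $\sigma(h-\sigma)$ by the scalar $\hat k(\sigma)=\int y^\sigma\,d\mathrm{vol}$. Here $y$ is height in the upper half-space, and the integral is over a ball of radius $R'$ centred at height one. Clearly $|\hat k(h/2+it)|\le\hat k(h/2)$. Moreover,
$$C^{-1}e^{\sigma R}\le\hat k(\sigma)\le CRe^{\sigma R}\qquad(h/2\le\sigma\le h).$$
The lower bound holds because the ball contains a unit ball centred at height $e^{R'-1}$. The upper bound holds because its slice at height $y\in[e^{-R'},e^{R'}]$ has Euclidean radius at most $(2y\cosh R')^{1/2}$.

Define $\sigma_f\in[h/2,h]$ by $\sigma_f(h-\sigma_f)=\min\{\lambda^{\rm new}(M_f),h^2/4\}$. Then
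$$\|\mathcal K_f\|\le CRe^{\sigma_fR},\qquad\text{and}\qquad\|\mathcal K_f\|\ge C^{-1}e^{\sigma_fR}\ \text{ if }\sigma_f>h/2.\tag{9.3}$$

Now fix a target $\sigma\in(\delta,h)$, and carry out the construction with $s\in(\delta,\sigma)$. By (9.1) and (9.3), $\sigma_{f_0}<\sigma$ for large $p$.

For the constant function $f\equiv0$, the action is $x*g=xZ(o,go)\rho(g)$. It preserves $\det x$ up to sign. So this cover is disconnected, and $\sigma_f=h$.

Change $f_0$ into the zero function one line at a time. Let $f$ be the first function in this sequence with $\sigma_f\ge\sigma$. Applying (9.2) and (9.3) to $f$ and its predecessor gives
$$C^{-1}e^{\sigma_fR}\le CRe^{\sigma R}+CR^6e^{sR}.$$
Hence $\sigma_f=\sigma+o(1)$, and $\lambda^{\rm new}(M_f)\to\sigma(h-\sigma)$ as $p\to\infty$.

This limit is positive, so $M_f$ is connected for large $p$. By Section 7, it is a manifold whose injectivity radius tends to infinity. This proves the theorem for $0<\lambda<\delta(h-\delta)$. The endpoints follow by a diagonal argument. ∎

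## 10. Dimension three

*Proof of Theorem 1.* Write $M=\Gamma\backslash\mathbb H^3$ and fix $K\in(1,2)$. Apply (Q1) to a torsion-free orientation-preserving subgroup of finite index. Then (Q2) gives a cubulation of $\Gamma$ whose hyperplane stabilizers are commensurable with $K$-quasi-Fuchsian groups.

A $K$-quasiconformal map of the sphere is $1/K$-Hölder. So the limit sets of these groups have Hausdorff dimension at most $K$. For convex cocompact groups, this dimension equals the critical exponent [Su].

Theorem 3 applies with $h=2$ and $\delta=K$, and gives every $\lambda\in[0,K(2-K)]$. Let $K\to1$ and take a diagonal sequence. ∎

*Proof of Corollary 2.* For a connected cover, $\lambda_1(M_i)=\min\{\lambda_1(M),\lambda^{\rm new}(M_i)\}$. So it suffices to find one closed orientable arithmetic 3-orbifold with $\lambda_1\ge1$.

We first show that a closed hyperbolic 3-orbifold of diameter less than $1.4$ has $\lambda_1\ge2$. We use a two-point maximum principle, as in the work of Andrews and Clutterbuck.

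Lift a nonconstant real eigenfunction $\psi$, of eigenvalue $\lambda$, to $\mathbb H^3$. Put $\omega(t)=\sin(t+0.1)$, which is positive and increasing on $[0,1.4]$. Maximize
$$\frac{\psi(z)-\psi(w)}{\omega(d_{\mathbb H^3}(z,w))}$$
over pairs at distance at most $1.4$. The maximum $c$ is positive. By invariance and the diameter bound, it is attained at a pair $z,w$ at distance $2t_0\in(0,1.4)$.

Let $j$ be the reflection exchanging $z$ and $w$. Let $t$ be signed distance from its mirror, positive at $z$. Near $z$ we have $\psi-\psi\circ j\le c\,\omega(2t)$, with equality at $z$. On functions of $t$, the nonnegative Laplacian is $-\partial_t^2-2\tanh t\,\partial_t$. Comparing Laplacians at $z$ gives
$$\lambda\ge4-4\tanh t_0\,\cot(2t_0+0.1)\ge2.$$

Now take the arithmetic Coxeter group $[5,3,4]$. Its fundamental tetrahedron is a barycentric simplex of the regular right-angled dodecahedron. The diameter of this tetrahedron is the circumradius of the dodecahedron,
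$$\operatorname{arccosh}\frac{3+\sqrt5}{2\sqrt2}<1.23 .$$

Let $M$ be the quotient by the orientation-preserving subgroup. Its eigenfunctions split into those that are even and those that are odd under the reflections. Nonconstant even eigenfunctions have eigenvalue at least $2$, by the argument above. Odd ones are Dirichlet eigenfunctions of a domain in $\mathbb H^3$, so they have eigenvalue at least $1$. Thus $\lambda_1(M)\ge1$. ∎
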